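\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\setlist{itemsep=.1em,topsep=.3em}
\newcommand{\E}{\mathbb E}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\wto}{\rightharpoonup}\newcommand{\tI}{\widetilde I}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{Wasserstein gradient flow for $\Phi^4_3$\\
and ergodicity up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the law of dynamical $\Phi^4_3$ on a torus is the unique
gradient flow of the relative entropy in the $L^2$ Wasserstein distance,
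at every coupling and mass. Its action equals its entropy production,
and the Jordan--Kinderlehrer--Otto scheme converges to it. The main
estimate is an HWI inequality with a constant independent of the volume.
It holds although the curvature of the lattice approximations tends to
$-\infty$. As a consequence, the equation on $\R^3$ has a unique
invariant measure and synchronizes exponentially fast whenever the
susceptibility is finite. This extends the weak-coupling theorem of
Duch, Hairer, Yi and Zhao to the entire high-temperature phase.
\end{abstract}

\section{Introduction}

Does the law of a singular stochastic field obey a variational
principle? In finite dimension, the law of a Langevin equation descends
the relative entropy as fast as the Wasserstein metric allows
\cite{JKO}. We prove this for the renormalized equation
\begin{equation}\label{spde}
 \partial_t\Phi=\Delta\Phi-\lambda\Phi^3-(m-\infty)\Phi+\sqrt2\,\xi,
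 \qquad \lambda>0,\quad m\in\R,
\end{equation}
in three dimensions \cite{Hairer,MW}. We then use it to determine the
long-time behavior on $\R^3$ throughout the high-temperature phase.

Assaad \cite{Assaad} computed the leading small-time Wasserstein action
of \eqref{spde}, for zero initial data and the cost of $H^{-3/4}$.
That cost gives the law a second moment. The cost that matches the
white noise is the one of $L^2$. We use the $L^2$ cost, allow it to be
infinite, and treat all times and all initial laws.

The obstacle is the counterterm. The usual theory rests on a lower
bound for the Hessian of the potential. At lattice spacing
$\varepsilon$, this Hessian has an eigenvalue of order
$-\lambda/\varepsilon$. The limiting measure is not even
quasi-invariant under smooth shifts \cite{Shift}. We need a substitute
for convexity that survives renormalization.

\subsection{An inequality in place of convexity}

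Let $\T_L=(\R/L\mathbb Z)^3$, $L\in\N$, and let $\mu_L$ be the
invariant measure of \eqref{spde} on $\T_L$. For laws $\nu,\sigma$ of
random distributions on $\T_L$, put
\[
 W(\nu,\sigma)^2=\inf_{X\sim\nu,\,Y\sim\sigma}\E\|X-Y\|_{L^2}^2
 \in[0,\infty],\qquad H(\nu)=\Ent(\nu|\mu_L).
\]
Here $\Ent$ is relative entropy. Define $I$ as the squared slope,
\begin{equation}\label{slope}
 \sqrt{I(\nu)}=\limsup_{W(\sigma,\nu)\to0}
 \frac{(H(\nu)-H(\sigma))_+}{W(\nu,\sigma)},
\end{equation}
with $I=\infty$ where $H=\infty$. Weak convergence means convergence in
law of each finite family of Fourier coefficients.

\begin{theorem}[HWI inequality]\label{th:hwi}
For every $\lambda>0$ and $m\in\R$ there is $C_0$, independent of $L$,
such that
\begin{equation}\label{hwi}
 H(\nu)-H(\sigma)\le
 C_0\bigl(W(\nu,\sigma)\sqrt{I(\nu)}+W(\nu,\sigma)^2\bigr)
\end{equation}
whenever $I(\nu)$ and $H(\sigma)$ are finite. The functional $I$ is
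convex and weakly lower semicontinuous. It is the $\Gamma$-limit of the
lattice Fisher informations.
\end{theorem}

\subsection{The two dynamical results}

Write $|\dot\rho_t|$ for the metric speed of a curve in the distance
$W$. Its square is the action. A \emph{gradient flow} is an absolutely
continuous curve with $H(\rho_0)<\infty$ and
\begin{equation}\label{edi}
 H(\rho_t)+\frac12\int_0^t|\dot\rho_s|^2\,ds
 +\frac12\int_0^tI(\rho_s)\,ds\le H(\rho_0)\qquad(t\ge0).
\end{equation}
The JKO scheme with step $h$ is
\begin{equation}\label{jko}
 \rho^h_0=\rho_0,\qquad
 \rho^h_{k+1}=\operatorname*{argmin}_\sigma
 \Bigl\{H(\sigma)+\frac{W(\sigma,\rho^h_k)^2}{2h}\Bigr\}.
\end{equation}
Both notions use only the measure $\mu_L$ and the $L^2$ norm.

\begin{theorem}[Gradient flow]\label{th:flow}
Let $\lambda>0$, $m\in\R$, and let $\rho_t$ be the law of a solution of
\eqref{spde} on $\T_L$.
\begin{enumerate}[label=(\alph*)]
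\item If $H(\rho_0)<\infty$, then $\rho$ is the unique gradient flow
starting at $\rho_0$, and
\begin{equation}\label{identity}
 |\dot\rho_t|^2=I(\rho_t)=-\frac d{dt}H(\rho_t)
 \qquad\text{for a.e. }t>0.
\end{equation}
\item If $H(\rho_0)<\infty$, the minimizers in \eqref{jko} exist and are
unique. For every $t$, $\rho^h_{\lceil t/h\rceil}\to\rho_t$ in total
variation as $h\downarrow0$.
\item There is $C=C(\lambda,m)$ such that, for every $L$ and every
initial law,
\begin{equation}\label{entropy}
 H(\rho_t)\le CL^3(1+t^{-2})\qquad(t>0).
\end{equation}
In particular, (a) and (b) apply after any positive time.
\end{enumerate}
\end{theorem}

The high-temperature phase is defined by a finite susceptibility
\cite{BD,BDW}:
\begin{equation}\label{chi}
 \bar\chi=\sup_L\chi_L<\infty,\qquad
 \chi_L=L^{-3}\int\langle\varphi,1\rangle^2\,\mu_L(d\varphi).
\end{equation}
This holds for every $m$ above the critical mass $m_c(\lambda)\in\R$.
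On $\R^3$, write $\Phi_t(\varphi)$ for the solution constructed in
\cite{DHYZ}. Its state space $\mathcal E$ is a weighted Besov space,
recalled in Section~\ref{se:infinite}.

\begin{theorem}[Ergodicity up to the critical point]\label{th:erg}
Assume \eqref{chi}. There are $C,\alpha>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item On every torus, for every initial law and $t\ge1$,
\[
 H(\rho_t)+W(\rho_t,\mu_L)^2\le CL^3e^{-2\alpha t}.
\]
\item On $\R^3$, for all $\varphi,\varphi'\in\mathcal E$,
$f\in C_c^\infty(\R^3)$ and $t\ge1$, solutions driven by the same noise
satisfy
\begin{equation}\label{sync}
 \E\bigl|\langle\Phi_t(\varphi)-\Phi_t(\varphi'),f\rangle\bigr|
 \le Ce^{-\alpha t}\|f\|_{L^1}.
\end{equation}
\item The equation on $\R^3$ has exactly one invariant measure on
$\mathcal E$. It is the limit of $\mu_L$, and it is invariant under all
Euclidean isometries.
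\end{enumerate}
\end{theorem}

\subsection{Why an integrable curvature defect suffices}

Add white noise of variance $t$ to the lattice field. The smoothed
measure has curvature at least $-k(t)$, uniformly in the spacing and
the volume. The function $k$ diverges at zero, but it is integrable
\cite{BD}.

Smoothing at scale $\tau$ lowers the entropy by at most about $\tau I$.
The classical HWI inequality at that scale has the error $k(\tau)W^2$.
We choose $\tau$ proportional to $W$. Integrability then makes the
second error $o(W)$. The smoothing scale thus depends on the pair of
laws, and no curvature bound at scale zero is needed.

Removing the cutoff requires a second idea, because $W$ is only lower
semicontinuous under weak convergence. The squared $L^2$ norm of a
smoothed density is an exponential moment of the overlap of two
independent fields. Gaussian domination controls this overlap, since
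$(1-\Delta)^{-1}$ is Hilbert--Schmidt in three dimensions. Hence the
smoothed laws converge in $W$.

On a torus, \eqref{hwi} and \eqref{identity} turn a bound on
$W(\rho_t,\mu_L)$ into a bound on the entropy. Both are proportional to
the volume. For constant initial data, translation invariance divides
out this factor, and order preservation gives \eqref{sync}. We need no
estimate on the speed of propagation.

\subsection{Earlier work and what is new}

Duch, Hairer, Yi and Zhao \cite{DHYZ} constructed the dynamics on
$\R^3$ and proved ergodicity for small $\lambda$. Bauerschmidt,
Dagallier and Weber \cite{BDW} reached the critical point in two
dimensions. Both papers leave the full three-dimensional
high-temperature phase open. The second singles out an entropy bound at
positive time as a missing step. Equation~\eqref{entropy} is such a
bound.

Entropy gradient flows in infinite dimension are known for log-concave
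measures \cite{ASZ}, on Wiener space \cite{FaSS}, and for lattice spin
systems \cite{HL}. These settings have a curvature bound. In metric
measure spaces, lower semicontinuity of the slope can replace that
bound \cite{Gigli,AGS2}, but it is then an assumption. Here we prove it.

We use several existing ideas. The HWI inequality is due to Otto and
Villani \cite{OV}. Integrating curvature along a Gaussian smoothing is
the method of Bauerschmidt and Bodineau \cite{BB}; see also
\cite{CE,Shenfeld}. The bound on $k$ comes from Bauerschmidt and
Dagallier \cite{BD}, through the correlation inequality of Ding, Song
and Sun \cite{DSS}. The overlap identity is the second-moment method of
signal detection \cite{IS}. We pass to the limit in \eqref{edi} as
Sandier and Serfaty do \cite{SS}, and the uniqueness argument is
Gigli's \cite{Gigli}. Comparison with extreme solutions is classical
for attractive systems \cite{Holley}; for \eqref{spde} on a fixed torus
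see \cite{GT}.

The new steps are the two-point inequality under an integrable defect
and its passage to the continuum. Section~\ref{se:principle} proves them
in an abstract form. Section~\ref{se:torus} treats the torus, and
Section~\ref{se:infinite} the whole space.

\section{A general principle for renormalized gradient flows}
\label{se:principle}

Let $\mathcal X=\R^\N$, with the product topology, and put
$|x|^2=\sum_jx_j^2\in[0,\infty]$. Define $W$ with the cost $|x-y|^2$.
Write $\wto$ for weak convergence of laws on $\mathcal X$.

We use the following standard facts. Both $W^2$ and $\Ent$ are jointly
convex and jointly weakly lower semicontinuous. Neither increases under
a common convolution. The distance $W$ satisfies the triangle
inequality and dominates a complete metric for weak convergence. Laws
with bounded entropy relative to a tight family are tight.

Let $\gamma_t$ be the law of independent $\mathcal N(0,t)$ coordinates,
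and put $\nu^t=\nu*\gamma_t$. Let $E_n\subset\mathcal X$ be spanned by
finitely many coordinate vectors. For laws on $E_n$, the other
coordinates of $\nu^t$ form a common independent factor. We omit it
when we write densities on $E_n$.

Let $\mu_n=e^{-V_n}dx$ be probability measures on $E_n$. Put
\[
 H_n(\nu)=\Ent(\nu|\mu_n),\qquad
 I_n(f\mu_n)=4\int|\nabla\sqrt f|^2\,d\mu_n,
\]
with $I_n=\infty$ unless $\nu=f\mu_n$ and $\sqrt f\in H^1_{\rm loc}$.
We assume:
\begin{enumerate}[label=(A\arabic*),start=0]
\item Each $V_n$ is smooth, with a Hessian bounded below by a constant
that may depend on $n$. Moreover $\mu_n\wto\mu$.
\item There is $\alpha>0$ such that $H_n\le I_n/(2\alpha)$ for all $n$.
\item There are $q_j>0$ with $\sum_jq_j^2<\infty$ such that
\[
 \int e^{\langle h,x\rangle}\mu_n(dx)
 \le\exp\Bigl(\frac12\sum_jq_jh_j^2\Bigr)\qquad(h\in E_n).
\]
\item The density $p_{n,t}$ of $\mu_n^t$ satisfies
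$\nabla^2\log p_{n,t}\le k_n(t)$ for $0<t\le\tau_0$, where $k_n\ge0$ is
continuous and
\[
 \kappa(\tau):=\sup_n\int_0^\tau k_n(t)\,dt
\]
is finite on $(0,\tau_0]$ and tends to zero as $\tau\downarrow0$.
\end{enumerate}
Put $H=\Ent(\cdot|\mu)$, and define $I$ and gradient flows by
\eqref{slope} and \eqref{edi}. Set
\[
 \Psi_\tau(w,i)=e^{\kappa(\tau)}w\sqrt i
 +\frac\tau2e^{2\kappa(\tau)}i+\frac{\kappa(\tau)}\tau w^2.
\]

\begin{theorem}[Integrable curvature defect]\label{th:principle}
Assume (A0)--(A3).
\begin{enumerate}[label=(\alph*)]
\item The functionals $I_n$ $\Gamma$-converge to $I$, which is convex
and weakly lower semicontinuous. Moreover
\begin{equation}\label{lsi}
 \frac\alpha2W(\nu,\mu)^2\le H(\nu)\le\frac1{2\alpha}I(\nu).
\end{equation}
\item If $I(\nu),H(\sigma)<\infty$ and $0<\tau\le\tau_0$, then
\begin{equation}\label{sharp}
 H(\nu)-H(\sigma)\le\Psi_\tau\bigl(W(\nu,\sigma),I(\nu)\bigr).
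\end{equation}
Inequality \eqref{hwi} holds with $C_0$ depending only on $\tau_0$ and
$\kappa(\tau_0)$.
\item Every $\rho_0$ of finite entropy starts a unique gradient flow. It
satisfies \eqref{identity} and the conclusion of
Theorem~\ref{th:flow}(b).
\item Let $\rho_0^n\wto\rho_0$ and $H_n(\rho_0^n)\to H(\rho_0)<\infty$.
Then the law at time $t$ of
\begin{equation}\label{sde}
 dX=-\nabla V_n(X)\,dt+\sqrt2\,dB,\qquad X_0\sim\rho^n_0,
\end{equation}
converges weakly to $\rho_t$. Likewise, gradient flows of $H$ converge
weakly at each time if their initial laws and initial entropies converge.
\end{enumerate}
\end{theorem}

The proof uses four lemmas.

\subsection{From densities to transport}

\begin{lemma}\label{le:density}
Suppose $W(\sigma,\pi)^2\le c\Ent(\sigma|\pi)$ for every $\sigma$. Let
$f,g$ be probability densities for $\pi$, and put $u=|f-g|$,
$\delta=\frac12\int u\,d\pi$. Then
\begin{equation}\label{density}
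 W(f\pi,g\pi)^2\le2c\Bigl(\int u\log_+u\,d\pi
 +2\delta\log\frac1\delta\Bigr).
\end{equation}
Hence $W(f_j\pi,f\pi)\to0$ if $f_j\to f$ in $L^2(\pi)$. The same holds
if $f_j\to f$ in $L^1(\pi)$ and $f_j\le F$ with $F\log_+F\in L^1(\pi)$.
\end{lemma}
\begin{proof}
Assume $\delta>0$ and put $\sigma_\pm=\delta^{-1}(f-g)_\pm\pi$. Leave
the common mass in place and move $\sigma_+$ to $\sigma_-$ through
$\pi$. This gives
\[
 W(f\pi,g\pi)^2\le\delta W(\sigma_+,\sigma_-)^2
 \le2c\delta\sum_\pm\Ent(\sigma_\pm|\pi)
 =2c\int u\log\frac u\delta\,d\pi .
\]
For the last assertions use $u\log_+u\le u^2$, or dominated convergence.
\end{proof}

The hypothesis holds for $\gamma_t$ with $c=2t$ \cite{Talagrand}. By
(A0), (A1) and \cite[Theorem~1]{OV}, it holds for $\mu_n$ with
$c=2/\alpha$.

Call $\sigma=f\mu$ \emph{simple} if $f$ is a bounded continuous function
of finitely many coordinates. Its lattice version
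$\sigma_n=f\mu_n/\mu_n(f)$ satisfies, for some $M$ and all large $n$,
\begin{equation}\label{simple}
 \sigma_n\le M\mu_n,\qquad\sigma_n\wto\sigma,\qquad
 H_n(\sigma_n)\to H(\sigma).
\end{equation}

\begin{lemma}\label{le:simple}
The first inequality in \eqref{lsi} holds. If $H(\sigma)<\infty$, there
are simple laws $\sigma^{(j)}$ converging to $\sigma$ in total variation
and in $W$, with $H(\sigma^{(j)})\to H(\sigma)$.
\end{lemma}
\begin{proof}
First replace the density $f$ by $f\wedge M$ and normalize. For large
$M$ the result is at most $2f$. Then approximate each bounded density in
$L^1(\mu)$ by uniformly bounded simple densities. In both steps the
entropies converge by dominated convergence.

The transport inequality passes from $\mu_n$ to simple laws by
\eqref{simple} and lower semicontinuity of $W$. It passes to $\sigma$
for the same reason. Lemma~\ref{le:density} now applies to $\pi=\mu$ and
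gives convergence in $W$ in both steps.
\end{proof}

\subsection{The inequality at a fixed cutoff}

\begin{lemma}\label{le:cutoff}
If $I_n(\nu),H_n(\sigma)<\infty$ and $0<\tau\le\tau_0$, then
\[
 H_n(\nu)-H_n(\sigma)\le
 \Psi_\tau\bigl(W(\nu^{\tau/2},\sigma^{\tau/2}),I_n(\nu)\bigr).
\]
\end{lemma}
\begin{proof}
\emph{The backward flow is Lipschitz.}
Fix $t\le\tau_0$. Let $X\sim\mu_n$, let $B$ be an independent Brownian
motion in $E_n$, and put $Y_s=X+B_{t-s}$. Given $Y_0=x$, the endpoint
$Y_t=X$ has law
\[
 K_t(x,d\varphi)\propto e^{-|x-\varphi|^2/2t}\mu_n(d\varphi).
\]
Differentiating $p_{n,t}$ twice gives
\begin{equation}\label{hessian}
 \nabla^2\log p_{n,t}(x)=-t^{-1}+t^{-2}\Cov K_t(x,\cdot).
\end{equation}
By time reversal, $dY_s=\nabla\log p_{n,t-s}(Y_s)\,ds+d\widetilde B_s$
for $s<t$. By \eqref{hessian} and (A3), the drift is globally Lipschitz
in space, locally uniformly in $s<t$. Two solutions with the same noise
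satisfy
\[
 \frac d{ds}|Y_s-Y_s'|^2\le2k_n(t-s)|Y_s-Y_s'|^2.
\]
Hence $K_t(x,\cdot)$ and $K_t(x',\cdot)$ can be coupled within distance
$e^{\kappa(t)}|x-x'|$.

\emph{The cost of smoothing.}
Write $\nu=f\mu_n$. The density of $\nu^t$ relative to $\mu_n^t$ is
$f_t=K_tf$. Put $I^t=\int|\nabla f_t|^2f_t^{-1}\,d\mu_n^t$. We claim that
\begin{equation}\label{smoothing}
 I^t\le e^{2\kappa(t)}I_n(\nu),\qquad
 H_n(\nu)-\Ent(\nu^t|\mu_n^t)\le\frac t2e^{2\kappa(t)}I_n(\nu).
\end{equation}
Suppose first that $f$ is smooth, positive, and constant outside a
compact set. The coupling gives
$|\nabla f_t|\le e^{\kappa(t)}K_t|\nabla f|$. By Cauchy--Schwarz,
\[
 |\nabla f_t|^2/f_t\le e^{2\kappa(t)}K_t(|\nabla f|^2/f).
\]
Integration against $\mu_n^t$ proves the first bound. The martingale
$M_s=f_{t-s}(Y_s)$ is bounded above and away from zero. It\^o's formula
for $M\log M$ gives
\[
 H_n(\nu)-\Ent(\nu^t|\mu_n^t)=\frac12\int_0^tI^r\,dr,
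\]
which proves the second bound.

For general $f$, choose $g_j\in C_c^\infty$ converging to $\sqrt f$ in
$H^1(\mu_n)$, and normalize $g_j^2+1/j$. These densities converge to $f$
in $L^1$. Their Fisher informations have upper limit at most
$I_n(\nu)$. Both left sides in \eqref{smoothing} are lower
semicontinuous under $L^1$ convergence. For the second, this holds
because it is the relative entropy of
$\nu(d\varphi)\mathcal N(\varphi,t)(dx)$ with respect to
$\nu^t(dx)K_t(x,d\varphi)$.

\emph{A good scale.}
By (A3), some $t\in[\tau/2,\tau]$ satisfies
$k_n(t)\le2\kappa(\tau)/\tau$. The potential of $\mu_n^t$ has Hessian at
least $-k_n(t)$. All laws involved have second moments, by (A2) and the
transport inequality. The classical two-point HWI inequality
(\cite{OV}; see also \cite[Sections~2.4 and~10.4]{AGS}) states that
\[
 \Ent(\nu^t|\mu_n^t)-\Ent(\sigma^t|\mu_n^t)
 \le W(\nu^t,\sigma^t)\sqrt{I^t}+\frac{k_n(t)}2W(\nu^t,\sigma^t)^2.
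\]
Now add \eqref{smoothing}, and use
$\Ent(\sigma^t|\mu_n^t)\le H_n(\sigma)$ and
$W(\nu^t,\sigma^t)\le W(\nu^{\tau/2},\sigma^{\tau/2})$.
\end{proof}

\subsection{Smoothing turns weak convergence into transport convergence}

\begin{lemma}\label{le:compact}
Let $\nu_n\le M\mu_n$ be probability measures with $\nu_n\wto\nu$. Then
$W(\nu_n^t,\nu^t)\to0$ for every $t>0$.
\end{lemma}
\begin{proof}
Put $N(x)^2=\sum_jq_jx_j^2$. Expanding (A2) at $h=0$ gives
$\int\langle h,x\rangle^2d\mu_n\le N(h)^2$. In particular
$\int x_j^2\,d\mu_n\le q_j$.

\emph{Laws carried by an ellipsoid.}
Suppose first that $N\le R$ holds $\nu_n$-almost surely for all $n$. For
a finitely supported $x$, the shift of $\gamma_t$ by $x$ has density
$e_x(y)=\exp(\langle x,y\rangle/t-|x|^2/2t)$, and
\[
 \int e_xe_{x'}\,d\gamma_t=e^{\langle x,x'\rangle/t}.
\]
The density of $\nu_n^t$ relative to $\gamma_t$ is
$g_n=\int e_x\,\nu_n(dx)$. By (A2),
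$\|g_n\|_{L^2(\gamma_t)}^2\le Me^{R^2/2t^2}$.

Let $\Pi_K$ keep the first $K$ coordinates. The conditional expectation
of $g_n$ given these coordinates is
$g_{n,K}=\int e_{\Pi_Kx}\,\nu_n(dx)$. Hence
\[
 \|g_n-g_{n,K}\|_{L^2(\gamma_t)}^2
 =\iint\bigl(e^{\langle x,x'\rangle/t}
 -e^{\langle\Pi_Kx,x'\rangle/t}\bigr)\,\nu_n(dx')\nu_n(dx).
\]
Use $|e^a-e^b|\le|a-b|(e^a+e^b)$, then $\nu_n\le M\mu_n$,
Cauchy--Schwarz and (A2) in the variable $x'$. The right side is at most
\[
 \frac{2M}te^{R^2/t^2}\int\Bigl(\sum_{j>K}q_jx_j^2\Bigr)^{1/2}\nu_n(dx)
 \le\frac{2M^{3/2}}te^{R^2/t^2}\Bigl(\sum_{j>K}q_j^2\Bigr)^{1/2}.
\]
This tends to zero as $K\to\infty$, uniformly in $n$.

For fixed $K$, the vector $\Pi_Kx$ stays in a compact set. Weak
convergence therefore shows that
\[
 \langle g_{n,K},g_{n',K}\rangle_{L^2(\gamma_t)}
 =\iint e^{\langle\Pi_Kx,x'\rangle/t}\,\nu_n(dx)\nu_{n'}(dx')
\]
converges as $n,n'\to\infty$. Thus $(g_{n,K})_n$, and then $(g_n)$, is
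Cauchy in $L^2(\gamma_t)$. Its limit is the density of $\nu^t$, since
$\nu_n^t\wto\nu^t$. Lemma~\ref{le:density} with $\pi=\gamma_t$ gives
$W(\nu_n^t,\nu^t)\to0$.

\emph{Removing the ellipsoid.}
In general, $\nu_n(N>R)\le MR^{-2}\sum_jq_j^2$. For large $R$, the
conditioned law $\nu_{n,R}=\nu_n(\,\cdot\,|N\le R)$ is at most
$2M\mu_n$. By \eqref{density} with $\pi=\mu_n$,
\[
 \sup_nW(\nu_n,\nu_{n,R})\le\omega(R),\qquad\omega(R)\to0.
\]
Take a subsequence realizing $\limsup_nW(\nu_n^t,\nu^t)$, and a further
one along which $\nu_{n,R}\wto\nu_R$. Then $W(\nu,\nu_R)\le\omega(R)$.
The first step and the triangle inequality bound the upper limit by
$2\omega(R)$. Let $R\to\infty$.
\end{proof}

\subsection{The limit and its gradient flow}

\begin{proof}[Proof of Theorem~\ref{th:principle}]
The weak topology has a countable base. Every subsequence therefore has
a further subsequence along which $I_n$ $\Gamma$-converges
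\cite[Theorem~8.5]{DM}. Work along it, and call the limit $\tI$. It is
weakly lower semicontinuous. It is convex, because recovery sequences
can be mixed. By (A1), $H\le\tI/(2\alpha)$. We prove the statements with
$\tI$ in place of $I$, and show along the way that $\tI=I$.

\emph{The inequality in the limit.}
Let $\tI(\nu)<\infty$. Choose $\nu_n=f_n\mu_n\wto\nu$ with
$I_n(\nu_n)\to\tI(\nu)$. By (A1), the entropies $H_n(\nu_n)$ are bounded
for large $n$. Hence $\nu_n(f_n>M)\le\delta_M:=C/\log M$. Take $M$ so
large that $\delta_M\le1/2$, and let $\nu_{n,M}$ be the normalization of
$(f_n\wedge M)\mu_n$. Then
\[
 \nu_{n,M}\le2M\mu_n,\qquad
 \nu_{n,M}\le\frac{\nu_n}{1-\delta_M},\qquad
 I_n(\nu_{n,M})\le\frac{I_n(\nu_n)}{1-\delta_M}.
\]
Along a subsequence, $\nu_{n,M}\wto\nu_M\le\nu/(1-\delta_M)$.

Let $\sigma$ be simple, with $\sigma_n$ as in \eqref{simple}.
Lemma~\ref{le:compact} gives
\[
 \lim_nW(\nu_{n,M}^{\tau/2},\sigma_n^{\tau/2})
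 =W(\nu_M^{\tau/2},\sigma^{\tau/2})\le W(\nu_M,\sigma).
\]
By Lemma~\ref{le:cutoff} and lower semicontinuity of the entropy,
\[
 H(\nu_M)-H(\sigma)\le
 \Psi_\tau\Bigl(W(\nu_M,\sigma),\frac{\tI(\nu)}{1-\delta_M}\Bigr).
\]
As $M\to\infty$, the bound $\nu_M\le\nu/(1-\delta_M)$ forces
$\nu_M\to\nu$ in total variation. Lemma~\ref{le:density} gives
$W(\nu_M,\nu)\to0$. This proves \eqref{sharp} for simple $\sigma$, and
Lemma~\ref{le:simple} removes that restriction.

\emph{Two choices of scale.}
Write $w=W(\nu,\sigma)>0$ and $i=\tI(\nu)$. For
$\tau=\min(\tau_0,w/\sqrt i)$, we have $\tau i\le w\sqrt i$ and
$w^2/\tau\le w\sqrt i+w^2/\tau_0$. This proves \eqref{hwi}.

Next take $\tau=\theta w$, with $\theta>0$ fixed, and let $w\to0$. Since
$\kappa(0+)=0$,
\[
 w^{-1}\Psi_{\theta w}(w,i)\longrightarrow\sqrt i+\theta i/2.
\]
Letting $\theta\downarrow0$ gives $I\le\tI$.

\emph{The chain rule.}
The space $S=\{\nu:W(\nu,\mu)<\infty\}$ is complete for $W$ and contains
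all laws of finite entropy. If $H(\sigma)<H(\nu)$, then
\[
 W(\nu,\sigma)\le2\sqrt{2H(\nu)/\alpha}\le\frac2\alpha\sqrt{\tI(\nu)}.
\]
Thus \eqref{hwi} bounds the global slope:
\[
 \sup_{\sigma\ne\nu}\frac{(H(\nu)-H(\sigma))_+}{W(\nu,\sigma)}
 \le C\sqrt{\tI(\nu)}.
\]
For a lower semicontinuous functional, the global slope is a strong
upper gradient and the local slope is a weak one
\cite[Theorem~1.2.5]{AGS}. Let $\rho$ be absolutely continuous, with
$\int\tI(\rho_s)^{1/2}|\dot\rho_s|\,ds<\infty$. The first property makes
$H(\rho_s)$ absolutely continuous. The second, with $I\le\tI$, gives
\begin{equation}\label{chain}
 |H(\rho_t)-H(\rho_s)|\le\int_s^t\tI(\rho_r)^{1/2}|\dot\rho_r|\,dr
 \qquad(0<s<t).
\end{equation}
By lower semicontinuity, $H(\rho_0)-H(\rho_t)$ obeys the same upper
bound with $s=0$.

\emph{Existence.}
Let $H(\rho_0)<\infty$. Initial laws $\rho_0^n$ as in (d) exist, by
\eqref{simple}, Lemma~\ref{le:simple} and a diagonal argument. Take any
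such sequence. Since $V_n$ is semiconvex, the laws $\rho^n_t$ of
\eqref{sde} satisfy \eqref{edi} with $H_n,I_n$
\cite[Section~11.2]{AGS}.

Their entropies are bounded, so they are tight. Their speeds are bounded
in $L^2(0,\infty)$, so the curves are equicontinuous. Along a
subsequence, $\rho^n_t\wto\rho_t$ for every $t$, and
$|\dot\rho^n|\to A$ weakly in $L^2$. Lower semicontinuity gives
$W(\rho_s,\rho_t)\le\int_s^tA$, hence $|\dot\rho|\le A$. Fatou's lemma
and $\Gamma$-convergence give
\[
 \int_0^t\tI(\rho_s)\,ds\le\liminf_n\int_0^tI_n(\rho^n_s)\,ds.
\]
Thus $\rho$ satisfies \eqref{edi} with $\tI$.

\emph{Identification of the slope.}
Let $H(\nu)<\infty$ and let $\rho$ be such a curve starting at $\nu$.
Put $i_t=t^{-1}\int_0^t\tI(\rho_s)\,ds$. Then
\[
 H(\nu)-H(\rho_t)\ge\frac{W(\nu,\rho_t)^2}{2t}+\frac t2i_t
 \ge W(\nu,\rho_t)\sqrt{i_t},\qquad
 \liminf_{t\downarrow0}i_t\ge\tI(\nu).
\]
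If $\rho_t\ne\nu$ for all $t>0$, this gives $I(\nu)\ge\tI(\nu)$.
Otherwise $i_t=0$ for some $t>0$, and $\tI(\nu)=0$ by lower
semicontinuity. Hence $\tI=I$. The limit does not depend on the
subsequence, which proves (a) and (b).

\emph{Uniqueness.}
By \eqref{chain}, Young's inequality and \eqref{edi}, every gradient
flow satisfies
\[
 H(\rho_0)-H(\rho_t)\le\int_0^t\sqrt{I(\rho_s)}\,|\dot\rho_s|\,ds
 \le\frac12\int_0^t\bigl(I(\rho_s)+|\dot\rho_s|^2\bigr)ds
 \le H(\rho_0)-H(\rho_t).
\]
Equality throughout proves \eqref{identity}. Let $\rho,\rho'$ be two
flows from $\rho_0$, and put $\bar\rho=(\rho+\rho')/2$. Apply the first
two inequalities to $\bar\rho$. Convexity of $W^2$ and $I$ gives
\[
 H(\rho_0)-H(\bar\rho_t)\le
 H(\rho_0)-\tfrac12H(\rho_t)-\tfrac12H(\rho'_t).
\]
Strict convexity of $H$ forces $\rho_t=\rho'_t$.

Uniqueness and the existence step prove the first part of (d). The same
compactness argument, with $H,I$ in place of $H_n,I_n$, proves the
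second part.

\emph{The variational scheme.}
The functional $H$ is nonnegative and has weakly compact sublevel sets.
The distance is weakly lower semicontinuous. So is the slope $\sqrt I$,
and by \eqref{chain} it is a strong upper gradient. These are the
hypotheses of \cite[Corollary~2.2.2, Proposition~2.2.3 and
Theorem~2.3.3]{AGS} on $(S,W)$. They give minimizers in \eqref{jko},
which are unique by strict convexity. They also show that every sequence
$h\downarrow0$ has a subsequence along which
$\sigma_h=\rho^h_{\lceil t/h\rceil}$ converges weakly to a gradient
flow, for all $t$, with convergence of the entropies. The limit is
$\rho_t$ by uniqueness.

Put $\pi_h=(\sigma_h+\rho_t)/2$. Since $\liminf H(\pi_h)\ge H(\rho_t)$,
\[
 \Ent(\sigma_h|\pi_h)+\Ent(\rho_t|\pi_h)
 =H(\sigma_h)+H(\rho_t)-2H(\pi_h)\longrightarrow0.
\]
Pinsker's inequality gives convergence in total variation.
\end{proof}

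\section{The \boldmath$\Phi^4_3$ model on a torus}\label{se:torus}

Fix $\eta=10^{-4}$. The state space on $\T_L$ is the closure of the
smooth functions in $\mathcal C^{-1/2-\eta}$. Write $P_t$ for the Markov
semigroup of \eqref{spde}.

Put $\varepsilon=L2^{-n}$, with $n$ large. On the lattice torus of
spacing $\varepsilon$, set $(f,g)=\varepsilon^3\sum_xf_xg_x$ and
\[
 \mu_{n,L}(d\varphi)\propto\exp\Bigl\{-\tfrac12(\varphi,-\Delta_\varepsilon\varphi)
 -\tfrac\lambda4(\varphi^4,1)
 -\tfrac{m+a_\varepsilon}2(\varphi,\varphi)\Bigr\}\,d\varphi .
\]
Here $a_\varepsilon=-3\lambda G(0)+6\lambda^2(G^3,1)$, and $G$ is the
Green function of $1-\Delta_\varepsilon$. For $0<t\le\infty$, let
$\chi_{n,L}(t)=\varepsilon^3\sum_x\E[\varphi_0\varphi_x]$, computed with
mass $m+1/t$.

The usual conventions for the counterterms differ by a shift of $m$ that
is bounded in $n$ and $L$. The constants below are uniform over bounded
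sets of masses. For the susceptibility bounds this follows from
Griffiths' inequality, by which $\chi_{n,L}$ decreases in $m$. We
therefore do not distinguish these conventions.

\subsection{The results we use}

All five statements hold for every $\lambda>0$ and $m\in\R$.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{Solutions.} Solutions on $\T_L$ are global and depend
continuously on the initial datum \cite{Hairer,MW}. The invariant
measure $\mu_L$ is unique and has full support
\cite[Theorem~1.12 and Corollary~1.13]{HSch}.

\item \emph{Lattice limit.} After piecewise constant extension,
$\mu_{n,L}$ converges weakly to $\mu_L$. The lattice Langevin dynamics
converge to \eqref{spde} in probability, uniformly over compact sets of
initial data. See \cite[Theorem~1.1]{HM} and \cite[Theorem~2.2 and its
proof]{HS}. Hence the stationary two-time laws converge.

\item \emph{Coming down from infinity.} Any two solutions with the same
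noise satisfy
\begin{equation}\label{down}
 \E\|\Phi_t-\Phi_t'\|_{L^2(\T_L)}^2\le CL^3(1+t^{-1}),
\end{equation}
with $C$ independent of $L$ and of the initial data. Indeed,
\cite[Theorem~2.1 and Remark~2.2]{MoW} subtract a Gaussian term that
depends only on the noise. For $t<1$, they bound the remainder on each
unit cube by $C(t^{-1/2}+\mathcal M)$. The variable $\mathcal M$ depends
only on the noise, and its moments are bounded uniformly in the cube and
in $L$. The Gaussian term cancels in the difference. Sum over the cubes,
and restart at time $t-1/2$ when $t\ge1$.

\item \emph{Susceptibility} \cite[Sections~1--2 and Proposition~4.1]{BD}.
For any lattice mass and external field, $\Cov(\varphi_x,\varphi_y)$ is
nonnegative and at most its value at zero field. For each $L$,
$\sup_n\chi_{n,L}(\infty)<\infty$. There are $\tau_0>0$ and $p\ge0$,
independent of $n$ and $L$, such that
\begin{equation}\label{bd}
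 \chi_{n,L}(t)\le t+p(t)\quad(t\le\tau_0),\qquad
 \int_0^{\tau_0}\frac{p(t)}{t^2}\,dt<\infty.
\end{equation}
Finally, $\mu_{n,L}$ satisfies the inequality in (A1) with
\begin{equation}\label{bdlsi}
 \frac1\alpha=\int_0^\infty\exp\Bigl(
 2\int_0^t\frac{\chi_{n,L}(s)-s}{s^2}\,ds\Bigr)dt.
\end{equation}

\item \emph{Gaussian domination} \cite{FSS}. The lattice has even side
length. Hence, if $(h,1)=0$,
\[
 \int e^{(h,\varphi)}\,d\mu_{n,L}
 \le\exp\bigl(\tfrac12(h,(-\Delta_\varepsilon)^{-1}h)\bigr).
\]
\end{enumerate}

\subsection{The hypotheses of the principle}

Let $(e_j)$ be the real orthonormal Fourier basis of $L^2(\T_L)$, with
integer frequencies $\ell_j$. The coordinates
$x_j=\langle\varphi,e_j\rangle$ embed the state space in $\mathcal X$.
They identify the two definitions of $W$.

On the lattice, complete the restrictions of the $e_j$ with
$|\ell_j|_\infty<2^{n-1}$ to a real orthonormal eigenbasis of
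$\Delta_\varepsilon$. Label the remaining vectors by distinct indices
$j$ with $|\ell_j|_\infty=2^{n-1}$. This identifies the lattice space
isometrically with a coordinate subspace $E_n$. The lattice dynamics
becomes \eqref{sde}, and the $j$th eigenvalue of $-\Delta_\varepsilon$
is at least $cL^{-2}|\ell_j|^2$.

\begin{proposition}\label{pr:verify}
For each $L$, the measures $\mu_{n,L}$ satisfy (A0)--(A3) with
$\mu=\mu_L$. The constants $\tau_0$ and $\kappa(\tau_0)$ can be bounded
independently of $L$. Under \eqref{chi}, $\alpha$ can also be chosen
independently of $L$, after discarding finitely many $n$ for each $L$.
\end{proposition}
\begin{proof}
\emph{Convergence.}
The lattice potential is smooth and semiconvex. For fixed $j$, the
coordinate $x_j$ equals the Fourier coefficient of the piecewise
constant extension, up to a factor tending to one. Thus (R2) gives (A0).

\emph{Curvature.}
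The measure $K_t(x,\cdot)$ is the lattice measure with mass $m+1/t$ and
external field $x/t$. By (R4) and Schur's test, its covariance operator
is at most $\chi_{n,L}(t)$. Equations \eqref{hessian} and \eqref{bd}
give (A3), with
\[
 k_n(t)=t^{-2}(\chi_{n,L}(t)-t)_+\le t^{-2}p(t).
\]

\emph{Gaussian domination.}
Put $\chi=\chi_{n,L}(\infty)$. By (R4), the Hessian of
$h\mapsto\log\int e^{(h,\varphi)}d\mu_{n,L}$ is at most $\chi$. This
function is even and vanishes at zero, so it is at most
$\frac\chi2(h,h)$. Use this for the constant part of $h$, and (R5) for
the rest. Cauchy--Schwarz gives (A2) with $q_j=C_L(1+|\ell_j|)^{-2}$.
These numbers are square summable in three dimensions.

\emph{The logarithmic Sobolev constant.}
In \eqref{bdlsi}, use (A3) for $s\le\tau_0$ and $\chi_{n,L}(s)\le\chi$
for $s>\tau_0$. This gives
\[
 \alpha^{-1}\le\tau_0e^{2\kappa(\tau_0)}\bigl(1+e^{2\chi/\tau_0}\bigr),
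\]
and hence (A1). By (A2), the variables $(\varphi,1)^2$ are uniformly
integrable. Thus $\chi_{n,L}(\infty)\to\chi_L$. Under \eqref{chi}, we
may take $\chi\le\bar\chi+1$ for all large $n$.
\end{proof}

Theorem~\ref{th:hwi} follows from Proposition~\ref{pr:verify} and
Theorem~\ref{th:principle}(a),(b).

\subsection{Identification and the entropy bound}

\begin{proof}[Proof of Theorem~\ref{th:flow}]
\emph{The flow is the law of the solution.}
Let $\rho_0=f\mu_L$ be simple, and start the lattice dynamics from its
lattice version. Let $g$ be a bounded continuous function of finitely
many coordinates. With stationary processes on both sides, (R2) gives
\[
 \int g\,d\rho^n_t=\frac{\E[f(X_0)g(X_t)]}{\mu_{n,L}(f)}
 \longrightarrow\E[f(\Phi_0)g(\Phi_t)]=\int g\,d(\rho_0P_t).
\]
By Theorem~\ref{th:principle}(d), $\rho_0P_t$ is the gradient flow.

For any $\rho_0$ of finite entropy, take simple laws $\rho_0^{(j)}$ as
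in Lemma~\ref{le:simple}. Then $\rho_0^{(j)}P_t\to\rho_0P_t$ in total
variation. The second part of Theorem~\ref{th:principle}(d) identifies
the limit with the gradient flow. Parts (a) and (b) now follow from
Theorem~\ref{th:principle}(c).

\emph{From transport to entropy.}
Suppose $H(\rho_0)<\infty$ and fix $t\le1$. Compare the solution with a
stationary one. By \eqref{down},
\[
 W(\rho_s,\mu_L)^2\le w^2:=CL^3/t\qquad(t/2\le s\le t).
\]
Put $y(s)=H(\rho_s)$, which is nonincreasing. Inequality \eqref{hwi}
with $\sigma=\mu_L$, together with \eqref{identity}, gives
\[
 y\le C_0w\sqrt{-y'}+C_0w^2\qquad\text{a.e. on }[t/2,t].
\]
If $y(t)>2C_0w^2$, then $-y'\ge y^2/(4C_0^2w^2)$ on this interval.
Integrating $(1/y)'$ gives $y(t)\le8C_0^2w^2/t$. In either case
$y(t)\le CL^3t^{-2}$. Monotonicity covers $t>1$. The constant does not
depend on $H(\rho_0)$.

\emph{Arbitrary initial laws.}
Fix $\varphi$ in the state space. By (R1), we may condition $\mu_L$ on
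the ball of radius $r$ about $\varphi$. The conditioned law has finite
entropy, so its evolution satisfies \eqref{entropy}. As $r\downarrow0$,
continuity in the initial datum shows that this evolution converges
weakly to $\delta_\varphi P_t$. Lower semicontinuity gives
\eqref{entropy} for $\rho_0=\delta_\varphi$. Convexity of $H$ gives it
for every initial law.
\end{proof}

\section{Ergodicity on \boldmath$\R^3$}\label{se:infinite}

Let $\mathcal E$ be the closure of $C_c^\infty(\R^3)$ in the space
$\mathcal C^{-1/2-\eta}$ with weight $(1+|x|^2)^{-\eta/2}$. We use the
following results from \cite[Theorems~2.2, 2.4, 2.5 and the subsequent
remarks]{DHYZ}.
\begin{enumerate}[label=(R\arabic*),start=6]
\item Equation \eqref{spde} defines a Markov process on $\mathcal E$.
For $t>0$, the map $\varphi\mapsto\Phi_t(\varphi)$ is almost surely
continuous. The semigroup commutes with Euclidean isometries.
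\item The torus solution $\Phi^L$ is the limit in probability of the
solutions with spatially mollified noise. Drive it by the periodization
of the noise on $\R^3$. If continuous $L$-periodic data $\varphi_L$
converge to $\varphi$ in the weighted norm, then
$\Phi^L_t(\varphi_L)\to\Phi_t(\varphi)$ in probability.
\item The periodically extended measures $\mu_L$ are tight on
$\mathcal E$. Each limit point is invariant.
\end{enumerate}
These results are written in \cite{DHYZ} for unit mass and every
$\lambda>0$. Their validity for every real mass is noted there after
Theorem~1.2. The factor $\sqrt2$ in \eqref{spde} only rescales the field
and the coupling.

\begin{proof}[Proof of Theorem~\ref{th:erg}]
\emph{Decay on a torus.}
Take $\alpha$ independent of $L$, as in Proposition~\ref{pr:verify}. By
\eqref{entropy}, $H(\rho_1)\le CL^3$. For $t\ge1$, \eqref{identity} and
\eqref{lsi} give $\frac d{dt}H(\rho_t)\le-2\alpha H(\rho_t)$. Integrate,
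and use \eqref{lsi} again for $W$. This proves (a).

\emph{The volume cancels.}
Start the torus solution from a constant $b>0$, and call its law
$\rho_t$. This law is translation invariant and lies at finite distance
from $\mu_L$. Its mean is therefore a constant function $\beta_b(t)$.
The measure $\mu_L$ is even. Testing an optimal coupling against the
function $1$ gives
\[
 L^3|\beta_b(t)|\le L^{3/2}W(\rho_t,\mu_L).
\]
By (a),
\begin{equation}\label{magnet}
 |\beta_b(t)|\le Ce^{-\alpha t}\qquad(t\ge1),
\end{equation}
uniformly in $b$ and $L$.

\emph{Order preservation.}
With mollified noise, the difference of two solutions solves a linear
heat equation with a locally bounded potential. The maximum principle
shows that ordered continuous data stay ordered. By (R7), this persists
in the limit, in the sense of distributions.

Let $\varphi,\varphi'$ be continuous on $\T_L$, and choose $b$ larger
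than their suprema in absolute value. Both solutions lie between
$\Phi^L_t(-b)$ and $\Phi^L_t(b)$. For $f,g\in C_c^\infty(\R^3)$ with
$g\ge|f|$, it follows that
\[
 |\langle\Phi^L_t(\varphi)-\Phi^L_t(\varphi'),f\rangle|
 \le\langle\Phi^L_t(b)-\Phi^L_t(-b),g\rangle.
\]
By the symmetry $\Phi\mapsto-\Phi$, the right side has expectation
$2\beta_b(t)\int g$. Take the infimum over $g$ and use \eqref{magnet}.
This proves \eqref{sync} on $\T_L$, with constants independent of $L$,
$\varphi$ and $\varphi'$.

\emph{Infinite volume.}
For $\varphi,\varphi'\in C_c^\infty(\R^3)$, the periodizations converge
in the weighted norm, because the weight vanishes at infinity. Thus
(R7) and Fatou's lemma give \eqref{sync} on $\R^3$. Density and (R6)
extend it to $\mathcal E$. This proves (b).

\emph{Invariant measures.}
Let $\nu,\nu'$ be invariant. Integrating \eqref{sync} against
$\nu\otimes\nu'$ gives, for every $t\ge1$,
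\[
 \Bigl|\int e^{i\langle\varphi,f\rangle}\,d\nu
 -\int e^{i\langle\varphi,f\rangle}\,d\nu'\Bigr|
 \le Ce^{-\alpha t}\|f\|_{L^1}.
\]
Hence $\nu=\nu'$. Existence and convergence of $\mu_L$ follow from (R8).
By (R6), the image of the invariant measure under an isometry is again
invariant. It therefore equals that measure.
\end{proof}

\section{Further remarks}

\paragraph{The action from zero.}
The curve studied in \cite{Assaad} starts at $\delta_0$, where the
entropy is infinite. Theorem~\ref{th:flow} applies to it at every
positive time. Since $H(\rho_t)\to0$ on each torus, \eqref{identity}
gives
\[
 \int_t^\infty|\dot\rho_s|^2\,ds=H(\rho_t)\le CL^3(1+t^{-2}).
\]
Thus the remaining $L^2$ action is exactly the relative entropy. This
action dominates the one for $H^{-3/4}$, up to a constant. We do not
recover the small-time constants of \cite{Assaad}, and we do not claim
that the power $t^{-2}$ is sharp for zero data.

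\paragraph{The measure determines the dynamics.}
No solution theory for \eqref{spde} enters
Theorem~\ref{th:principle}. Under (A1)--(A3), weak convergence of the
Gibbs measures alone implies convergence of the Langevin laws. Some
hypothesis like (A3) is necessary. On $\R$, the potentials
$V_n(x)=x^2/2+\cos nx+c_n$ satisfy (A0)--(A2), and $\mu_n$ converges to
the standard Gaussian. By periodic homogenization, the dynamics converge
to an Ornstein--Uhlenbeck process with a strictly smaller diffusivity.

\paragraph{What remains open here.}
Theorems~\ref{th:hwi} and~\ref{th:flow} hold at every temperature.
Theorem~\ref{th:erg} says nothing about $m=m_c$ when the susceptibility
is infinite, and its rate degenerates as $\bar\chi\to\infty$. We prove
no contraction estimate in $W$ between two arbitrary solutions. The
correlation inequality in (R4) and the order argument are specific to
scalar fields.

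\section*{Dependencies}

Lemmas~\ref{le:density} and~\ref{le:simple} use (A0) and (A1).
Lemma~\ref{le:cutoff} is the only place where the curvature bound
enters, and Lemma~\ref{le:compact} the only place where
$\sum_jq_j^2<\infty$ is needed. The equation enters through (R2) to
identify the flow, through (R1) and (R3) to bound the entropy, and
through (R6)--(R8) to pass to $\R^3$.

\begin{thebibliography}{99}\small
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in
metric spaces and in the space of probability measures}, 2nd ed.,
Birkh\"auser, 2008.
\bibitem{AGS2} L. Ambrosio, N. Gigli, G. Savar\'e, Calculus and heat flow
in metric measure spaces and applications to spaces with Ricci bounds
from below, \emph{Invent. Math.} 195 (2014).
\bibitem{ASZ} L. Ambrosio, G. Savar\'e, L. Zambotti, Existence and
stability for Fokker--Planck equations with log-concave reference
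measure, \emph{Probab. Theory Related Fields} 145 (2009).
\bibitem{Assaad} O. J. Assaad, Small-time Wasserstein action for KPZ and
$\Phi^4_3$, arXiv:2610.38785.
\bibitem{BB} R. Bauerschmidt, T. Bodineau, Log-Sobolev inequality for the
continuum sine-Gordon model, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BD} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for
the $\varphi^4_2$ and $\varphi^4_3$ measures, \emph{Comm. Pure Appl.
Math.} 77 (2024); arXiv:2202.02295.
\bibitem{BDW} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock
uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.
\bibitem{CE} Y. Chen, R. Eldan, Localization schemes: a framework for
proving mixing bounds for Markov chains, \emph{FOCS} 2022.
\bibitem{DM} G. Dal Maso, \emph{An introduction to $\Gamma$-convergence},
Birkh\"auser, 1993.
\bibitem{DSS} J. Ding, J. Song, R. Sun, A new correlation inequality for
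Ising models with external fields, \emph{Probab. Theory Related Fields}
186 (2023).
\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite
volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
\bibitem{FaSS} S. Fang, J. Shao, K.-T. Sturm, Wasserstein space over the
Wiener space, \emph{Probab. Theory Related Fields} 146 (2010).
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.}
50 (1976).
\bibitem{GT} B. Gess, P. Tsatsoulis, Synchronization by noise for the
stochastic quantization equation in dimensions 2 and 3, \emph{Stoch.
Dyn.} 20 (2020).
\bibitem{Gigli} N. Gigli, On the heat flow on metric measure spaces:
existence, uniqueness and stability, \emph{Calc. Var. PDE} 39 (2010).
\bibitem{Hairer} M. Hairer, A theory of regularity structures,
\emph{Invent. Math.} 198 (2014).
\bibitem{Shift} M. Hairer, (Lack of) quasi-shift invariance of the
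$\Phi^4_3$ measure, in M. Abouzaid et al., \emph{First Proof},
arXiv:2602.05192.
\bibitem{HM} M. Hairer, K. Matetski, Discretisations of rough stochastic
PDEs, \emph{Ann. Probab.} 46 (2018).
\bibitem{HSch} M. Hairer, P. Sch\"onbauer, The support of singular
stochastic partial differential equations, \emph{Forum Math. Pi} 10
(2022).
\bibitem{HS} M. Hairer, R. Steele, The $\Phi^4_3$ measure has
sub-Gaussian tails, \emph{J. Stat. Phys.} 186 (2022).
\bibitem{HL} R. Herry, T. Lebl\'e, Gradient flow of the infinite-volume
free energy for lattice systems of continuous spins, arXiv:2502.06500.
\bibitem{Holley} R. Holley, Possible rates of convergence in finite
range, attractive spin systems, \emph{Contemp. Math.} 41 (1985).
\bibitem{IS} Yu. I. Ingster, I. A. Suslina, \emph{Nonparametric
goodness-of-fit testing under Gaussian models}, Springer, 2003.
\bibitem{JKO} R. Jordan, D. Kinderlehrer, F. Otto, The variational
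formulation of the Fokker--Planck equation, \emph{SIAM J. Math. Anal.}
29 (1998).
\bibitem{MoW} A. Moinat, H. Weber, Space-time localisation for the
dynamic $\Phi^4_3$ model, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{MW} J.-C. Mourrat, H. Weber, The dynamic $\Phi^4_3$ model comes
down from infinity, \emph{Comm. Math. Phys.} 356 (2017).
\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by
Talagrand and links with the logarithmic Sobolev inequality,
\emph{J. Funct. Anal.} 173 (2000).
\bibitem{SS} E. Sandier, S. Serfaty, Gamma-convergence of gradient flows
with applications to Ginzburg--Landau, \emph{Comm. Pure Appl. Math.} 57
(2004).
\bibitem{Shenfeld} Y. Shenfeld, Exact renormalization groups and
transportation of measures, \emph{Ann. Henri Poincar\'e} 25 (2024).
\bibitem{Talagrand} M. Talagrand, Transportation cost for Gaussian and
other product measures, \emph{Geom. Funct. Anal.} 6 (1996).
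\end{thebibliography}
\end{document}
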